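\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Gm{\mathbb G_m}
\def\Qa{\overline{\mathbb Q}}
\def\Qp{{\mathbb Q}_p}
\def\Qpa{\overline{\mathbb Q}_p}
\def\Rsc{R^{\mathrm{sc}}}
\def\fn{\mathfrak n}
\def\fu{\mathfrak u}
\def\fe{\mathfrak e}

\DeclareMathOperator{\Endom}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\D}{\mathbf D}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Theorem}

\theoremstyle{definition}
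\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Galois representations generated by abelian varieties]{The $p$-adic Galois representations generated by \\ abelian varieties over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a finite extension of $\Qp$. We determine which $p$-adic representations of the absolute Galois group of $K$ belong to the tannakian category generated by the Tate modules of abelian varieties over $K$. Nothing is assumed about $p$, the ramification, or the semisimplicity of the representation. The criterion involves only the algebraic monodromy group, its Hodge cocharacters and its Frobenius element.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
Let $p$ be any prime, $K$ a finite extension of $\Qp$ whose residue field has $q$ elements, and $G_K$ its absolute Galois group. Representations of $G_K$ are continuous and finite dimensional over $\Qpa$. For an abelian variety $A$ over $K$ write $H^i(A)=H^i_{\text{\'et}}(A_{\overline K},\Qpa)$. A representation $V$ has {\em abelian type} if it is a subquotient of a finite sum
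$$\bigoplus_{j} H^{i_j}(A_j)(n_j).$$
These representations form the tannakian category generated by the $p$-adic Tate modules. The problem is to decide, from $V$ alone, whether it has abelian type. We solve it for all $K$ and all $V$. This is the case of abelian motives in the local analogue of the Fontaine--Mazur problem; we do not determine the representations coming from arbitrary varieties.

\medskip
The corresponding problem for polarisable Hodge structures is solved by the classification of Satake and Deligne (\cite{De2}, \cite{Mi}). On the $p$-adic side, Serre~\cite{Se} found restrictions on the reductive groups attached to $p$-divisible groups, and Wintenberger~\cite{Wi1} studied the converse when the residue field is algebraically closed. When the residue field is finite the Frobenius has to be taken into account. Volkov~\cite{Vo} characterised the Tate modules themselves, for $K=\Qp$, $p\neq 2$ and good reduction over a tame extension. Results on characters and complex multiplication are in~\cite{CCO}, Appendix~B. None of these works describes the category generated by the Tate modules, which is not semisimple.

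\medskip
A representation of abelian type is de Rham, and the question is insensitive to finite extensions of $K$. So assume that $V$ is semistable and that the Zariski closure $G$ of the image of $G_K$ is connected. Let $U$ be the unipotent radical of $G$, let $R=G/U$, and let $\Rsc$ be the simply connected cover of the derived group of $R$. Put $\fu=\Lie U$ and $\fn=\fu/[\fu,\fu]$. Fontaine's theory provides a Frobenius element $\Phi\in G$ and a Hodge cocharacter $\mu_\sigma$ for each embedding $\sigma:K\to\Qpa$. When the eigenvalues of $\Phi$ are Weil numbers, their weights define a cocharacter $w$, and each $p$-adic valuation $v$ of $\Qa$ defines a Newton cocharacter $\nu_v$.

Say that a representation of $R$ is bounded by an interval if the weights of all the $\mu_\sigma$ and all the $\nu_v$ lie in that interval. A projective representation $R\to\PGL(W)$ is {\em narrow} if $\Endom(W)$ has weight zero and is bounded by $[-1,1]$, or if it comes from a linear representation bounded by $[0,1]$ or by $[-1,0]$. Consider the following conditions:
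\begin{itemize}
\item[(1)] $\Phi$ is semisimple and its eigenvalues are Weil numbers
\item[(2)] $w$ is central in $R$
\item[(3)] An element of $\Rsc$ acting trivially on every narrow $W$ has trivial image in $R$
\item[(4)] A Lie polynomial in $\fn$ that vanishes under every equivariant map $\fn\to\Endom(W)$, with $W$ narrow, vanishes in $\fu$.
\end{itemize}
Condition $(2)$ says that the composition factors of $V$ are pure. Condition $(4)$ is made precise in section~\ref{sec:conditions}; it is empty when $V$ is semisimple.

\begin{mthm}[see theorem~\ref{mainthm}]
Let $V$ be a representation of $G_K$. The following are equivalent:
\begin{itemize}
\item[(i)] $V$ has abelian type
\item[(ii)] $V$ is de Rham and satisfies $(1)$, $(2)$, $(3)$, and $(4)$.
\end{itemize}
\end{mthm}

Two of the obstructions have no counterpart for polarisable Hodge structures. The first comes from the valuations $v$ other than the one induced by $\Qpa$, on which weak admissibility says nothing. For instance, suppose that $G\supseteq\SL(V)$ and that $(1)$ and $(2)$ hold. Then $V$ has abelian type if and only if its Hodge--Tate weights at each $\sigma$ differ by at most one and $q\alpha/\beta$ is an algebraic integer for any two eigenvalues $\alpha,\beta$ of $\Phi$ (corollary~\ref{slcor}). The second comes from the identities of special Jordan algebras. We construct a crystalline representation whose Hodge cocharacters are minuscule and whose composition factors are characters of abelian type, but which does not have abelian type (proposition~\ref{glennieprop}).

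\medskip
The proof passes through a class of representations, called small, that have the Hodge--Tate weights and the Frobenius eigenvalues of an $H^1(A)$. We first show that they have abelian type. In the pure case we combine the theorems of Honda--Tate and Serre--Tate with a $p$-adic approximation of polarisations, which is the method of~\cite{Vo}. In the mixed case we add a degeneration. We then lift each narrow projective representation to a small one, by twisting its Frobenius with a Weil number chosen at all the places above $p$ at once. Lifts through central extensions are studied in~\cite{Wi2} and~\cite{Pa}, and Newton cocharacters are used to study monodromy groups of abelian varieties in~\cite{Pi}. Finally we lift the filtered module of $V$ through a unipotent extension, where there is no obstruction.

\medskip
Section~\ref{sec:prelim} collects the facts we need on filtered modules, Weil numbers and monodromy groups. Small representations are the subject of section~\ref{sec:small} (theorem~\ref{smallthm}). Section~\ref{sec:narrow} compares them with narrow ones (propositions~\ref{resprop} and~\ref{liftprop}). The main theorem is proved in section~\ref{sec:main}, and section~\ref{sec:ex} contains examples.

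\section{Representations and their invariants}
\label{sec:prelim}
Let $d=[K:\Qp]$, let $k$ be the residue field of $K$, with $q=p^f$ elements, and let $K_0$ be the maximal unramified subfield. Put $\Sigma=\Hom_{\Qp}(K,\Qpa)$. Let $\Qa$ be the algebraic closure of $\Q$ in $\Qpa$. The letter $v$ denotes a $p$-adic valuation of $\Qa$, always normalised by $v(q)=1$. The valuation of $\Qpa$ with this normalisation is $v_0$.

\subsection{Filtered modules}
\label{sec:filmod}
By a {\em filtered module} we mean a finite dimensional $\Qpa$-vector space $D$ with an automorphism $\Phi$, an endomorphism $N$ such that $N\Phi=q\Phi N$, and a finite decreasing $\Z$-filtration $\Fil_\sigma$ for each $\sigma\in\Sigma$. A submodule is a subspace stable under $\Phi$ and $N$, with the induced filtrations. Put
$$t_H(D)=\sum_{\sigma\in\Sigma}\sum_{j\in\Z} j\dim \mathrm{gr}^j_\sigma D \quad\text{and}\quad t_N(D)=d\,v_0(\det\Phi).$$
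The module $D$ is {\em admissible} if $t_H(D)=t_N(D)$ and $t_H(D')\leq t_N(D')$ for all submodules $D'$. If a submodule and the corresponding quotient are admissible then so is $D$.

By the theorem of Colmez and Fontaine~\cite{CF} there is an exact tensor equivalence $\D$ from semistable representations of $G_K$ to admissible filtered modules. One obtains $\D(V)$ from the covariant module $D_{\mathrm{st}}(V)$ by taking its component at one embedding of $K_0$, putting $\Phi=\varphi^f$, and moving all the filtrations to this component by powers of $\varphi$; see~\cite{BM} \S3.1 for the coefficients. The representation is crystalline when $N=0$. We speak of the jumps and the Frobenius eigenvalues of $V$ for those of $\D(V)$. Thus $\Qpa(-1)$ has all jumps equal to $1$ and eigenvalue $q$. A crystalline character is a pair
$$\bigl(a,(n_\sigma)\bigr)\in \Qpa^{\times}\times\Z^\Sigma \quad\text{with}\quad \sum_\sigma n_\sigma=d\,v_0(a).$$

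Restriction to a finite extension $K'$ replaces $q$ and $\Phi$ by the same power of each. The filtration at an embedding of $K'$ above $\sigma$ is a transform of $\Fil_\sigma$ by a power of $\Phi$. Every de Rham representation becomes semistable over some finite extension~\cite{Be}.

\begin{rem}
\label{sloperem}
Let $D$ be admissible with $N=0$ and $\Phi$ semisimple. If all the jumps lie in an interval $I$, then $v_0(\alpha)\in I$ for each eigenvalue $\alpha$. Indeed, $\alpha$ is the eigenvalue both of a submodule and of a quotient of dimension one.
\end{rem}

\subsection{Weil numbers}
A {\em Weil number} of weight $m\in\Z$ is an element of $\Qa$ that is integral over $\Z[1/p]$ and has absolute value $q^{m/2}$ under every complex embedding. Finitely many Weil numbers lie in a common CM field, in which $\alpha\bar\alpha=q^m$ for $\alpha$ of weight $m$. They are units away from $p$.

\begin{lem}
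\label{weillem}
Let $M\subset\Qa$ be a CM field and $m\in\Z$. Let $t$ be a function from the places of $M$ above $p$ to $\Q$ such that $t(v)+t(\bar v)=m$. Then there is a Weil number $c$ of weight $m$ with $v(c)=t(v|_M)$ for all $v$.
\end{lem}

\begin{proof}
The class group of $M$ is finite. So for some $n\geq1$ there is an $a\in M$ that is a unit away from $p$ and has $v(a)=nt(v)$ for all $v$. Then $a\bar a=q^{nm}u$, where $u$ is a unit of the maximal real subfield. Take for $c$ a $2n$th root of $a^2/u$.
\end{proof}

\begin{lem}
\label{twistlem}
Let $\alpha_1,\dots,\alpha_n$ be Weil numbers of weight zero with $|v(\alpha_i/\alpha_j)|\leq1$ for all $i,j,v$. Let $h\in\Q$ satisfy $h+v_0(\alpha_i)\in[0,1]$ for all $i$. Then there is a Weil number $c$ of weight one such that $v_0(c)=h$ and $v(c\alpha_i)\in[0,1]$ for all $i,v$.
\end{lem}

\begin{proof}
Choose a CM field $M$ containing the $\alpha_i$ and an imaginary quadratic field in which $p$ splits. Then $v\neq\bar v$ for each place $v$ of $M$ above $p$. The interval
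$$I_v=\bigl[-\min_i v(\alpha_i),\;1-\max_i v(\alpha_i)\bigr]$$
is nonempty, has rational endpoints, and satisfies $I_{\bar v}=1-I_v$. Moreover $h\in I_{v_0}$. We may therefore choose rational numbers $t(v)\in I_v$ with $t(v)+t(\bar v)=1$ and $t(v_0)=h$. Now apply lemma~\ref{weillem}.
\end{proof}

\subsection{Monodromy groups}
\label{sec:mono}
Algebraic groups are linear and defined over $\Qpa$, and we identify them with their groups of points. The {\em monodromy group} of a representation is the Zariski closure of the image of $G_K$. Write $\langle Y\rangle$ for the category generated by a representation $Y$ under sums, tensor products, duals and subquotients. It is the category of algebraic representations of the monodromy group of $Y$. In particular, if $V\in\langle Y\rangle$ then this group maps onto the monodromy group of $V$.

\medskip
A {\em datum} in an algebraic group $G$ is a family $\delta=\bigl(\Phi,N,(\mu_\sigma)_{\sigma\in\Sigma}\bigr)$, where $\Phi\in G$, $N\in\Lie G$ satisfies $\mathrm{Ad}(\Phi)N=q^{-1}N$, and the $\mu_\sigma$ are cocharacters of $G$. It turns each algebraic representation $M$ of $G$ into a filtered module $M_\delta$, with $\Fil^j_\sigma$ the sum of the weight spaces of $\mu_\sigma$ of weight at least $j$. The functor $M\mapsto M_\delta$ respects tensor products and exact sequences, filtrations included. So all the $M_\delta$ are admissible as soon as this holds for $M$ irreducible. We then call $\delta$ admissible.

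Let $V$ be semistable with monodromy group $G$. There is a datum $\delta$ in $G$ together with an isomorphism of tensor functors
$$\D(M)\simeq M_\delta, \quad M\in\langle V\rangle.$$
Indeed, any two fibre functors over $\Qpa$ are isomorphic, and in characteristic zero an exact tensor filtration on a fibre functor is split by a cocharacter (\cite{Sa} IV.2.4). The elements $\Phi$, $N$ and the filtrations are unique up to simultaneous conjugation in $G$, and the conjugacy class of each $\mu_\sigma$ is well defined. We call $\delta$ a datum of $V$.

\medskip
Assume further that $G$ is connected and that $\Phi$ is semisimple with Weil numbers as eigenvalues on $V$. Let $T$ be a maximal torus containing $\Phi$. The weights of $V$ generate the character group of $T$, so $\chi(\Phi)$ is a Weil number for every character $\chi$. Define a cocharacter $w$ and rational cocharacters $\nu_v$ of $T$ by
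$$\langle\chi,w\rangle=\text{weight of }\chi(\Phi), \qquad \langle\chi,\nu_v\rangle=v\bigl(\chi(\Phi)\bigr).$$
There are only finitely many distinct $\nu_v$. A finite extension of $K$ changes neither $G$, nor $w$, nor the $\nu_v$, nor the set of conjugacy classes of the $\mu_\sigma$.

A representation of $G$ is {\em pure} if $w$ has a single weight on it. It is {\em bounded by} an interval $I$ if the weights of all the $\mu_\sigma$ and all the $\nu_v$ lie in $I$.

\subsection{Change of base field}
By the K\"unneth formula and the isomorphism $H^1(A)^{\vee}\simeq H^1(A)(1)$, a representation has abelian type if and only if it lies in $\langle H^1(A)\rangle$ for some abelian variety $A$ over $K$.

\begin{lem}
\label{extlem}
Let $K'/K$ be finite. A representation $V$ of $G_K$ has abelian type if and only if its restriction to $G_{K'}$ does.
\end{lem}

\begin{proof}
Only the descent needs an argument. Suppose $V|_{G_{K'}}\in\langle H^1(B)\rangle$ and put $A=\Res_{K'/K}B$. As $B$ is a quotient of $A_{K'}$, the restriction of $V$ is a subquotient of that of some $M\in\langle H^1(A)\rangle$. Then $V\subseteq\Ind(V|_{G_{K'}})$ is a subquotient of $M\otimes\Ind 1$. For any elliptic curve $E$ over $K$, the representation $\Ind1$ is a summand of $H^1(\Res_{K'/K}E_{K'})\otimes H^1(E)^{\vee}$.
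\end{proof}

From now on we enlarge $K$ whenever it is convenient.

\section{Small representations}
\label{sec:small}

\subsection{Definition and weight filtration}

\begin{defn}
A representation is {\em small} if it is semistable, its jumps lie in $\{0,1\}$, its Frobenius is semisimple, and each eigenvalue $\alpha$ is a Weil number with $v(\alpha)\in[0,1]$ for all $v$.
\end{defn}

Such an $\alpha$ has weight $0$, $1$ or $2$. By Kronecker's theorem it is a root of unity in the first case and $q$ times a root of unity in the last. After an unramified extension these roots of unity are equal to $1$, and we always assume that this is so.

\begin{lem}
\label{weightlem}
A small representation $Y$ has a canonical filtration $Y_0\subseteq Y_1\subseteq Y$ such that $Y_0$ is trivial, $Y_1/Y_0$ is crystalline with eigenvalues of weight one, and $Y/Y_1$ is a sum of copies of $\Qpa(-1)$.
\end{lem}

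\begin{proof}
Let $D_i\subseteq D=\D(Y)$ be the sum of the eigenspaces of weight at most $i$. It is a submodule, since $N$ lowers weights by two. The jumps being $0$ or $1$, we have
$$t_H(D_0)\geq0=t_N(D_0) \quad\text{and}\quad t_H(D/D_1)\leq d\dim(D/D_1)=t_N(D/D_1).$$
Admissibility forces equality in both. So $D_0$ and $D_1$ are admissible, and all jumps are $0$ on $D_0$ and $1$ on $D/D_1$. Finally $N$ vanishes on $D_1/D_0$.
\end{proof}

\begin{lem}
\label{H1lem}
If $A$ is an abelian variety over $K$, then $H^1(A)$ becomes small over a finite extension.
\end{lem}

\begin{proof}
The representation is de Rham with jumps $0$ and $1$. Enlarge $K$ so that it is semistable and $A$ has split semistable reduction. By Raynaud's uniformisation~\cite{Ra}, $H^1(A)$ has a filtration with graded pieces $\Qpa^{\,r}$, $H^1(B)$ and $\Qpa(-1)^r$, where $B$ has good reduction. The Frobenius of $H^1(B)$ is induced by the Frobenius endomorphism of the special fibre. Hence it is semisimple, and its eigenvalues are algebraic integers and Weil numbers of weight one. Different graded pieces have no common eigenvalue, so $\Phi$ is semisimple.
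\end{proof}

\subsection{The pure case}
The following lemma is the approximation argument of~\cite{Vo} \S5.3, where it is attributed to B\"ultel. We recall the proof.

\begin{lem}
\label{pollem}
Let $A$ be an abelian variety over $k$, let $\Gamma$ be a $p$-divisible group isogenous to $A[p^\infty]$, and let $\Lambda:\Gamma\to\Gamma^{\vee}$ be an antisymmetric isogeny. Then there is a quasi-isogeny $\psi:A[p^\infty]\to\Gamma$ such that $\psi^{\vee}\Lambda\psi$ is induced by a polarisation of $A$.
\end{lem}

\begin{proof}
Choose a polarisation $\lambda$, with Rosati involution $\dag$ on $E=\Q\otimes\Endom_k(A)$. By Tate's theorem~\cite{WM}, $E_p=\Qp\otimes E$ is the endomorphism algebra of $A[p^\infty]$. For any quasi-isogeny $\psi$ we have $\psi^{\vee}\Lambda\psi=\lambda s$, with $s=s^{\dag}$ invertible in $E_p$. Replacing $\psi$ by $\psi g$ changes $s$ into $g^{\dag}sg$. These elements form an open subset of the symmetric part of $E_p$, because $x\mapsto x^{\dag}s+sx$ maps onto that part.

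This open set contains a symmetric $s'\in E$, and also $s'+p^n$ for $n$ large. The eigenvalues of $s'$ are real, so those of $s'+p^n$ are positive for $n$ large. Then $m^2\lambda(s'+p^n)$ is a polarisation for a suitable integer $m$ (\cite{Mu} \S21).
\end{proof}

\begin{prop}
\label{pureprop}
Let $Y$ be a $\Qp$-linear crystalline representation such that $\Qpa\otimes Y$ is small, with eigenvalues of weight one. Then $Y^{\vee}$ is a direct summand of $V_p(B)$ for an abelian variety $B$ over $K$ with good reduction.
\end{prop}

\begin{proof}
By Kisin's theorem (\cite{Ki} Cor.2.2.6), valid for all $p$, we have $Y^{\vee}=V_p(\mathcal H_1)$ for a $p$-divisible group $\mathcal H_1$ over $O_K$. The Dieudonn\'e isocrystal $D$ of its special fibre is $D_{\mathrm{cris}}(Y)$ (\cite{Fo}).

For an irreducible $P\in\Qp[X]$ with $P(0)\neq0$, the ring $K_0[\varphi]/\bigl(P(\varphi^f)\bigr)$ is a cyclic algebra over $\Qp[X]/(P)$. It is therefore simple and has a unique simple module. So isocrystals over $k$ on which $\varphi^f$ is semisimple are sums of simple ones, and the latter are classified by $P$. By Honda's theorem~\cite{Ho} there is an abelian variety $A_0$ over $k$ whose Frobenius has all the eigenvalues of $\varphi^f$ on $D$ among its own. Replacing $A_0$ by a power, we find that its isocrystal is $D\oplus D'$ for some $D'$. This $D'$ is the isocrystal of a $p$-divisible group over $k$, which lifts to a $p$-divisible group $\mathcal H_2$ over $O_K$ (\cite{Il}).

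Put $\mathcal H=\mathcal H_1\times\mathcal H_2$ and $\mathcal G=\mathcal H\times\mathcal H^{\vee}$, and let $\Lambda:\mathcal G\to\mathcal G^{\vee}$ be the standard antisymmetric isomorphism. The special fibre $\mathcal G_k$ is isogenous to the $p$-divisible group of $A_0\times A_0^{\vee}$. Apply lemma~\ref{pollem} and change the abelian variety by an isogeny. We get an abelian variety $A$ over $k$, an isomorphism $A[p^\infty]\simeq\mathcal G_k$, and a polarisation $\lambda$ of $A$ inducing $m\Lambda_k$ for some positive integer $m$. The Serre--Tate theorem~\cite{Ka} lifts $(A,\lambda)$ to a polarised formal abelian scheme over $O_K$ with $p$-divisible group $\mathcal G$. It is algebraic by Grothendieck's existence theorem. Take for $B$ its generic fibre.
\end{proof}

\subsection{The mixed case}
We use Deligne's symmetric description of $1$-motives (\cite{De1} \S10.2). Let $B$ be a principally polarised abelian variety over $K$, and identify it with its dual. Consider a $1$-motive $M=[\Z^r\to S]$, where $S$ is an extension of $B$ by $\Gm^a$. To give $M$ is to give points $x_1,\dots,x_a$ and $y_1,\dots,y_r$ of $B(K)$, and a $K$-point of the Poincar\'e biextension above each pair $(y_i,x_j)$.

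\begin{lem}
\label{motivelem}
If $B$ has good reduction, then $V_p(M)$ is a subquotient of $V_p(A)$ for an abelian variety $A$ over $K$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_n$ be the list of the $x_j$ followed by the $y_i$. Extend the given points of the biextension to a symmetric family of $K$-points $\tau_{ij}$ above the pairs $(z_i,z_j)$. This defines a symmetric $1$-motive $M'=[\Z^n\to S']$. We recover $M$ from $M'$ by passing to a sublattice and to a quotient of the torus, so $V_p(M)$ is a subquotient of $V_p(M')$.

The biextension extends over $O_K$, so the $\tau_{ij}$ have valuations, which form a symmetric matrix. The diagonal points $\tau_{ii}$ were not prescribed. Multiplying them by a suitable power of $p$ makes this matrix definite, of whichever sign we wish. We thus obtain a polarised degeneration datum. Mumford's construction gives an abelian variety $A$ with $V_p(A)\simeq V_p(M')$ (\cite{FC} III.7, \cite{Ra}).
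\end{proof}

\begin{thm}
\label{smallthm}
Every small representation has abelian type.
\end{thm}

\begin{proof}
A small representation has a model over a finite extension of $\Qp$, and its conjugates under $\gal(\Qpa/\Qp)$ are small. Restricting scalars, we may assume that its dual is $\Qpa\otimes Y$ for a $\Qp$-linear $Y$. The filtration of lemma~\ref{weightlem} is canonical, hence defined over $\Qp$. By proposition~\ref{pureprop} we may add a direct summand to $Y$ so that there are $Y'\subseteq Y''\subseteq Y$ with
$$Y'\simeq\Qp(1)^a,\qquad Y''/Y'\simeq V_p(B),\qquad Y/Y''\simeq\Qp^{\,b},$$
where $B$ has good reduction. After a finite extension and an isogeny, $B$ is principally polarised.

The Kummer map identifies $\Q\otimes B(K)$ with the space of de Rham classes in $H^1\bigl(K,V_p(B)\bigr)$ (\cite{BK} Example~3.11). Hence the extension $Y''^{\vee}(1)$ of $\Qp^{\,a}$ by $V_p(B)$ is given, after rescaling the basis, by $a$ points of $B(K)$. These define an extension $S$ of $B$ by $\Gm^a$ with $V_p(S)\simeq Y''$.

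Now $Y$ is given by $b$ classes in $H^1\bigl(K,V_p(S)\bigr)$ whose images in $H^1\bigl(K,V_p(B)\bigr)$ are de Rham. The map $S(K)\to B(K)$ is surjective, and $H^1\bigl(K,\Qp(1)\bigr)$ is spanned by Kummer classes. So our classes are $\Qp$-linear combinations of the Kummer classes of finitely many points $s_1,\dots,s_r\in S(K)$. These points define a $1$-motive $M$, and $Y$ is the pullback of $V_p(M)\to\Qp^{\,r}$ along a linear map $\Qp^{\,b}\to\Qp^{\,r}$. In particular $Y\subseteq V_p(M)\oplus\Qp^{\,b}$. We conclude by lemmas~\ref{motivelem} and~\ref{extlem}.
\end{proof}

\section{Narrow representations}
\label{sec:narrow}

\subsection{Definition of narrow representations}
Let $R$ be a connected reductive group. Assume that it is the monodromy group of a semistable representation whose Frobenius is semisimple with Weil numbers as eigenvalues. A homomorphism $R\to\PGL(W)$ makes $\Endom(W)$ a linear representation of $R$. It also lifts uniquely to a linear action of $\Rsc$ on $W$.

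\begin{defn}
\label{narrowdefn}
A projective representation $R\to\PGL(W)$ is {\em narrow} if one of the following holds:
\begin{itemize}
\item[(a)] $\Endom(W)$ is pure of weight zero and bounded by $[-1,1]$, or
\item[(b)] it comes from a linear representation of $R$ bounded by $[0,1]$ or by $[-1,0]$.
\end{itemize}
\end{defn}

When $w$ is central in $R$, the irreducible constituents of a narrow representation are narrow of type (a).

\subsection{From small to narrow}

\begin{prop}
\label{resprop}
Let $X$ be a small semisimple representation with connected monodromy group $\widetilde R$. Assume that $G_K\to R$ factors through a surjection $\widetilde R\to R$, with kernel $Z$. Then:
\begin{itemize}
\item[(i)] $w$ is central in $R$
\item[(ii)] $\Endom(X)^Z$ is $R$-equivariantly a product of algebras $\Endom(W_i)$ with $W_i$ narrow
\item[(iii)] An element of $\Rsc$ acting trivially on all the $W_i$ has trivial image in $R$.
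\end{itemize}
\end{prop}

\begin{proof}
By lemma~\ref{weightlem} the irreducible summands of $X$ are pure. So the weight cocharacter is central in $\widetilde R$, which gives (i).

The group $Z$ is reductive. Its isotypic components $X_i$ in $X$ are stable under $\widetilde R$, because $\widetilde R$ is connected. Each $\Endom(X_i)^Z$ is a matrix algebra $\Endom(W_i)$ on which $R$ acts by automorphisms, and $\Endom(X)^Z$ is their product. If $X_i$ is pure, then $W_i$ has type (a), since $\Endom(W_i)\subseteq\Endom(X_i)$. Otherwise $X_i$ contains the trivial representation or $\Qpa(-1)$, by lemma~\ref{weightlem}. In the first case $Z$ acts trivially on $X_i$, which is then a representation of $R$ bounded by $[0,1]$. In the second case $Z$ acts trivially on $X_i(1)$, which is bounded by $[-1,0]$. Either way $W_i$ has type (b). This proves (ii).

The group $\Rsc$ is a direct factor of $\widetilde R^{\mathrm{sc}}$, so $\Rsc\to R$ lifts to a homomorphism $j:\Rsc\to\widetilde R$ with normal image. The commutator group of this image and $Z$ is connected and lies in their intersection, which is finite. So they commute, and $\Rsc$ acts on $X$ through $\prod_i\GL(W_i)$. An element acting trivially on all the $W_i$ is therefore killed by $j$.
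\end{proof}

\subsection{From narrow to small}

\begin{prop}
\label{liftprop}
Let $G_K\to\PGL(W)$ be a continuous homomorphism. Assume that $\Endom(W)$ is crystalline with jumps in $\{-1,0,1\}$ and semisimple Frobenius, and that its eigenvalues are Weil numbers $\alpha$ of weight zero with $|v(\alpha)|\leq1$ for all $v$. Then the homomorphism lifts to a small representation of $G_K$ on $W$.
\end{prop}

\begin{proof}
Let $n=\dim W$. A datum of $\Endom(W)$ gives a semisimple element and a family of cocharacters of $\PGL(W)$. Lift the cocharacters to $\GL(W)$, with weights in $\{0,1\}$. Lift the element to $\Phi_1\in\SL(W)$, with eigenvalues $\alpha_1,\dots,\alpha_n$. As $\alpha_i^n=\prod_j\alpha_i/\alpha_j$, these are Weil numbers of weight zero.

For $c\in\Qpa^{\times}$ let $D_c$ be the space $W$ with the lifted filtrations, with $\Phi=c\Phi_1$, and with $N=0$. Then
$$\Endom(D_c)\simeq\D\bigl(\Endom(W)\bigr)$$
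as algebras in the category of filtered modules. The number $h=t_H(D_c)/nd$ does not depend on $c$.

We claim that $D_c$ is admissible when $v_0(c)=h$. Put $\deg=t_H-t_N$, so that $\deg D_c=0$. If $D'$ is a submodule of $D_c$, then $\Hom(D_c/D',D')$ is a submodule of $\Endom(D_c)$ of degree
$$\dim(D_c/D')\deg D'-\dim D'\deg(D_c/D')=n\deg D'.$$
Hence $\deg D'\leq0$, as claimed.

Remark~\ref{sloperem} now shows that $h+v_0(\alpha_i)\in[0,1]$ for all $i$. So we may choose $c$ as in lemma~\ref{twistlem}. The representation $X$ with $\D(X)=D_c$ is small, and there is an equivariant isomorphism of algebras $\Endom(X)\simeq\Endom(W)$. Any such isomorphism is induced by a linear isomorphism $X\simeq W$, which gives the lift.
\end{proof}

\begin{cor}
\label{liftcor}
Assume that $w$ is central in $R$, and let $W$ be narrow. Then $G_K\to R\to\PGL(W)$ lifts to a small semisimple representation on $W$.
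\end{cor}

\begin{proof}
The eigenvalues of $\Phi$ on $\Lie R$ have weight zero, so $N=0$. For type (a) apply proposition~\ref{liftprop}. For type (b) take the linear representation or its twist by $\Qpa(-1)$. The lift is semisimple because $R$ is reductive.
\end{proof}

\subsection{Characters}

\begin{lem}
\label{charlem}
A crystalline character whose Frobenius is a Weil number is a product of small characters and of inverses of small characters.
\end{lem}

\begin{proof}
By lemma~\ref{twistlem}, with $n=1$ and $\alpha_1=1$, every element of $\{0,1\}^\Sigma$ is the family of jumps of a small character of weight one. Multiplying by such characters and their inverses we first make all the jumps zero. Using a small character with zero jumps we then make the weight zero.

The eigenvalue $a$ now has $v_0(a)=0$. Write $a=b^m$, with $m$ so large that $|v(b)|\leq1$ for all $v$. Apply lemma~\ref{twistlem} to the numbers $1,b$ with $h=0$. The characters with zero jumps and eigenvalues $c$ and $cb$ are small, and $a=(cb/c)^m$.
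\end{proof}

\section{Representations of abelian type}
\label{sec:main}

\subsection{The conditions}
\label{sec:conditions}
Let $V$ be a de Rham representation. Enlarge $K$ so that $V$ is semistable with connected monodromy group $G$. Fix a Levi decomposition $G=U\rtimes R$. The quotient $R$ is the monodromy group of the semisimplification $V^{\mathrm{ss}}$. Put $\fu=\Lie U$ and $\fn=\fu/[\fu,\fu]$. Let $L(\fn)=\bigoplus_{i\geq1}L_i(\fn)$ be the free Lie algebra on $\fn$. Choose an $R$-equivariant section $\fn\to\fu$; it extends to a surjection
$$\pi:L(\fn)\to\fu.$$
Consider the following conditions:
\begin{itemize}
\item[(1)] $\Phi$ is semisimple and its eigenvalues are Weil numbers
\item[(2)] $w$ is central in $R$
\item[(3)] An element of $\Rsc$ acting trivially on every narrow $W$ has trivial image in $R$
\item[(4)] $\pi(J)=0$, where $J$ is the intersection of the kernels of all $R$-equivariant Lie algebra homomorphisms $L(\fn)\to\Endom(W)$ with $W$ narrow.
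\end{itemize}
The last three presuppose the first. By section~\ref{sec:mono} the conditions do not depend on the extension of $K$. The arguments below apply to any choice of the Levi decomposition and of the section. The ideal $J$ is graded, because an equivariant map $\fn\to\Endom(W)$ may be multiplied by any scalar.

\subsection{The reductive quotient}

\begin{prop}
\label{ssprop}
If $V$ satisfies $(1)$, $(2)$, and $(3)$, then $V^{\mathrm{ss}}\in\langle X\rangle$ for some small semisimple representation $X$.
\end{prop}

\begin{proof}
It suffices to treat an irreducible representation $M$ of $R$. It remains irreducible under $\Rsc$. By $(3)$, the common kernel of the irreducible narrow representations acts trivially on $M$. This class of representations is stable under duality. Hence there is an $\Rsc$-equivariant embedding
$$M\hookrightarrow W_1\otimes\dots\otimes W_n$$
with $n\geq0$ and each $W_i$ irreducible and narrow. Let $X_i$ be a small lift of $W_i$, as in corollary~\ref{liftcor}.

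Given $g\in G_K$, pick $g'\in\Rsc$ with the same image as $g$ in the adjoint group of $R$. On $M$ and on each $X_i$, the element $g$ acts as a scalar multiple of $g'$. So the image $M'$ of $M$ in $X_1\otimes\dots\otimes X_n$ is stable under $G_K$, and $M\simeq M'\otimes\chi$ for a character $\chi$. As $\chi$ is contained in $\Hom(M',M)$, it is crystalline and its Frobenius is a Weil number. Take for $X$ the sum of the $X_i$ and of the small characters given by lemma~\ref{charlem}.
\end{proof}

\subsection{The unipotent radical}

\begin{prop}
\label{unipprop}
If $V$ satisfies $(1)$, $(2)$, $(3)$, and $(4)$, then after a finite extension $V\in\langle Y\rangle$ for some small representation $Y$.
\end{prop}

\begin{proof}
We first construct a group $\widetilde G$ above $G$. Choose $c$ such that $\pi$ kills $L_i(\fn)$ for all $i>c$. The spaces $L_i(\fn)$ are finite dimensional, so finitely many narrow representations suffice to cut out $J$ in degrees at most $c$. Lift them by corollary~\ref{liftcor}, and add the representation of proposition~\ref{ssprop}. We get a small semisimple $X$ with $V^{\mathrm{ss}}\in\langle X\rangle$, and a $G_K$-equivariant Lie algebra homomorphism
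$$\theta:L(\fn)\to\Endom(X)$$
whose kernel on $L_i(\fn)$ is $J\cap L_i(\fn)$ for $i\leq c$. Enlarge $K$ so that the monodromy group $\widetilde R$ of $X$ is connected. It maps onto $R$, and $\theta$ is $\widetilde R$-equivariant.

Put $W=X\otimes\Qpa[t]/(t^{c+1})$. The map $x\mapsto t\,\theta(x)$ on $\fn$ extends to a homomorphism $L(\fn)\to\Endom(W)$ with kernel $J+\bigoplus_{i>c}L_i(\fn)$. Its image $\tilde\fu$ is the Lie algebra of a unipotent group $\widetilde U$ normalised by $\widetilde R$. By $(4)$, the map $\pi$ factors through $\tilde\fu$. We obtain a closed subgroup of $\GL(W)$ together with a surjection
$$\widetilde G=\widetilde U\rtimes\widetilde R\longrightarrow U\rtimes R=G.$$

We now lift a datum $\delta=\bigl(\Phi,N,(\mu_\sigma)\bigr)$ of $V$ to $\widetilde G$. Every torus of $G$ is conjugate under $U$ to a torus of $R$. After conjugating $\delta$ we may thus assume that $\Phi\in R$. We may also write $\mu_\sigma=u_\sigma\mu'_\sigma u_\sigma^{-1}$, with $u_\sigma\in U$ and $\mu'_\sigma$ a cocharacter of $R$. By $(2)$ we have $N\in\fu$.

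By lemma~\ref{weightlem}, $X$ is crystalline. Let $\bigl(\widetilde\Phi,0,(\tilde\mu_\sigma)\bigr)$ be a datum of $X$ in $\widetilde R$. Its image in $R$ is a datum of $V^{\mathrm{ss}}$. After conjugating it in $\widetilde R$, we may therefore assume that $\widetilde\Phi$ maps to $\Phi$ and that the image of $\tilde\mu_\sigma$ defines the same filtration as $\mu'_\sigma$. Lift each $u_\sigma$ to some $\tilde u_\sigma\in\widetilde U$. Since $\widetilde\Phi$ is semisimple, we can lift $N$ to some $\widetilde N\in\tilde\fu$ with $\mathrm{Ad}(\widetilde\Phi)\widetilde N=q^{-1}\widetilde N$. Put
$$\tilde\delta=\bigl(\widetilde\Phi,\widetilde N,(\tilde u_\sigma\tilde\mu_\sigma\tilde u_\sigma^{-1})\bigr).$$

An irreducible representation $M$ of $\widetilde G$ factors through $\widetilde R$, and $M_{\tilde\delta}$ is then the filtered module of an object of $\langle X\rangle$. So $\tilde\delta$ is admissible. Consequently $M\mapsto\D^{-1}(M_{\tilde\delta})$ is an exact tensor functor from representations of $\widetilde G$ to representations of $G_K$. It sends $V$, viewed as a representation of $\widetilde G$, to $V$. It sends $W$ to a representation $Y$ having the same Frobenius and the same jumps as $X^{c+1}$, so $Y$ is small. As $W$ is faithful, $V$ is a subquotient of a sum of tensor products of $W$ and $W^{\vee}$. Applying the functor gives $V\in\langle Y\rangle$.
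\end{proof}

\subsection{The main theorem}

\begin{thm}
\label{mainthm}
Let $K$ be a finite extension of $\Qp$ and $V$ a representation of $G_K$. The following are equivalent:
\begin{itemize}
\item[(i)] $V$ has abelian type
\item[(ii)] $V$ is de Rham and satisfies conditions $(1)$, $(2)$, $(3)$, and $(4)$.
\end{itemize}
\end{thm}

\begin{proof}
Assume (ii). Then (i) follows from proposition~\ref{unipprop}, theorem~\ref{smallthm} and lemma~\ref{extlem}.

Assume (i). By lemma~\ref{H1lem} we may suppose that $V\in\langle Y\rangle$, where $Y$ is small and has connected monodromy group $\widetilde G$. So $V$ is de Rham and satisfies $(1)$. The surjection $\widetilde G\to G$ maps the unipotent radical $\widetilde U$ onto $U$. Levi subgroups being conjugate, we can choose a Levi subgroup $\widetilde R$ of $\widetilde G$ mapping onto $R$. Let $X$ be the space $Y$ with $G_K$ acting through $\widetilde G\to\widetilde R$. It is the semisimplification of $Y$, so it is small. Proposition~\ref{resprop} gives $(2)$ and $(3)$.

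Since $\widetilde R$ is reductive, the section $\fn\to\fu$ lifts to an $\widetilde R$-equivariant map $\fn\to\Lie\widetilde U$. Hence $\pi$ factors through an $\widetilde R$-equivariant homomorphism
$$\tilde\pi:L(\fn)\to\Lie\widetilde U\subseteq\Endom(X).$$
The kernel $Z$ of $\widetilde R\to R$ acts trivially on $\fn$, so $\tilde\pi$ takes values in $\Endom(X)^Z$. By proposition~\ref{resprop} this is a product of algebras $\Endom(W_i)$ with $W_i$ narrow. Thus $\tilde\pi(J)=0$, and $(4)$ follows.
\end{proof}

\begin{rem}
The theorem also covers a $\Qp$-linear representation $V$. If $\Qpa\otimes V$ has abelian type, the subquotient is defined over a finite extension of $\Qp$. Restricting scalars shows that $V$ is a subquotient of a sum of Tate twists of cohomology groups with coefficients in $\Qp$.
\end{rem}

\begin{rem}
Condition $(3)$ can be read from a table. On each simple factor of the adjoint group of $R$ some $\mu_\sigma$ is nontrivial, for otherwise the Lie algebra of that factor would be an unramified representation and the factor would be commutative. A nontrivial narrow representation of the factor has just two weights under this cocharacter, and they are consecutive. By~\cite{De2} 1.3.9 or~\cite{Se} \S3, the irreducible representations with this property are the exterior powers of the standard representation in type $A$, the spin representation in type $B$, the standard one in type $C$, and the standard or half-spin ones in type $D$. It remains to test these few representations against the other $\mu_\sigma$ and the $\nu_v$.
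\end{rem}

\begin{cor}
\label{slcor}
Let $V$ be a semistable representation whose monodromy group contains $\SL(V)$. Then $V$ has abelian type if and only if
\begin{itemize}
\item[(a)] $\Phi$ is semisimple and its eigenvalues are Weil numbers of a single weight,
\item[(b)] for each $\sigma$ the jumps of $\Fil_\sigma$ differ by at most one, and
\item[(c)] $q\alpha/\beta$ is an algebraic integer for any two eigenvalues $\alpha,\beta$.
\end{itemize}
\end{cor}

\begin{proof}
Here $U$ is trivial and $\Rsc=\SL(V)$. Condition (a) is $(1)$ together with $(2)$. Granting it, (b) and (c) say that $V$ is narrow, and this implies $(3)$. Conversely assume $(3)$ and $\dim V>1$. There is an irreducible narrow $W$ on which $\SL(V)$ acts nontrivially. Then $\Endom(W)$ contains $\Lie\SL(V)$, so $\Endom(V)$ is bounded by $[-1,1]$.
\end{proof}

\section{Some examples}
\label{sec:ex}

\subsection{Dimension two}
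Let $V$ have dimension two and satisfy $(1)$. If $G$ is a torus then $V$ has abelian type. If $G\supseteq\SL(V)$ the answer is given by corollary~\ref{slcor}. Its condition (c) does not follow from the others.

\begin{ex}
Let $K=\Qp$. Apply lemma~\ref{weillem} to a quartic CM field in which $p$ splits completely. We get a Weil number $b$ of weight zero with $v_0(b)=0$ and $v(b)=1$ for some other $v$. Let $D$ have $N=0$, eigenvalues $b\sqrt p$ and $b^{-1}\sqrt p$, and jumps $0$ and $1$, with $\Fil^1$ different from the two eigenlines. Over every finite extension these eigenlines are the only proper nonzero submodules, and they have $t_H<t_N$. So $D$ defines a crystalline representation $V$ with $G\supseteq\SL(V)$. It is pure of weight one, and by~\cite{Ki} its dual is a summand of $\Qpa\otimes V_p(\mathcal G)$ for a $p$-divisible group $\mathcal G$ over $\Z_p$. But $p/b^2$ is not an algebraic integer. Hence neither $V$ nor any of its twists by a de Rham character has abelian type.
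\end{ex}

In the remaining case $V$ is a nonsplit extension of $\chi_2$ by $\chi_1$. Then $R$ is a torus, and $L(\fn)=\fu$ is the character $\chi=\chi_1/\chi_2$.

\begin{cor}
Such an extension has abelian type if and only if $\chi$ has weight zero and is bounded by $[-1,1]$, or $\chi$ is bounded by $[0,1]$ or by $[-1,0]$.
\end{cor}

\begin{proof}
Conditions $(2)$ and $(3)$ hold, and $(4)$ says that $\chi$ occurs in $\Endom(W)$ for a narrow $W$. If $\chi$ is as stated, take $W=1\oplus\chi$. Conversely, by corollary~\ref{liftcor} a character occurring in $\Endom(W)$ is a quotient of two small characters. If they have the same weight we are in the first case. If not, one of them is $1$ or $\Qpa(-1)$ by lemma~\ref{weightlem}, and we are in the second.
\end{proof}

\subsection{Representations of K3 type}
Rationality of the characteristic polynomial can make the conditions at the other valuations automatic. This gives a local form of the Kuga--Satake construction.

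\begin{cor}
Let $V$ be crystalline, with an invariant nondegenerate quadratic form and jumps $-1,0,\dots,0,1$ at each $\sigma$. Assume that $\Phi$ is semisimple, that its characteristic polynomial lies in $\Q[X]$, and that its eigenvalues are Weil numbers of weight zero. Then $V$ has abelian type.
\end{cor}

\begin{proof}
Adding a trivial summand and enlarging $K$, we may assume that $n=\dim V$ is odd and that $G_K$ acts through $\SO(V)$. Let $\SO(V)\to\PGL(W)$ be the projective spin representation, so that $\Endom(W)\simeq\bigoplus_i\bigwedge^{2i}V$. The jumps of $\Endom(W)$ lie in $\{-1,0,1\}$, and by remark~\ref{sloperem} its eigenvalues satisfy $|v_0(\alpha)|\leq1$. They are permuted by $\gal(\Qa/\Q)$, so $|v(\alpha)|\leq1$ for all $v$. By proposition~\ref{liftprop} and theorem~\ref{smallthm}, $\Endom(W)$ has abelian type. It contains $\bigwedge^{n-1}V\simeq V$.
\end{proof}

\subsection{An obstruction from Jordan algebras}
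Call a cocharacter of $G$ minuscule if its weights on $\Lie G$ lie in $\{-1,0,1\}$. The Hodge cocharacters of a representation of abelian type are minuscule. We show that this property cannot replace condition $(4)$.

\begin{prop}
\label{glennieprop}
Let $K$ have even degree $d\geq110$. There is a crystalline representation of $G_K$ that has $\Phi=1$ and minuscule Hodge cocharacters, whose composition factors are characters of abelian type, and which does not have abelian type.
\end{prop}

\begin{proof}
Let $\fe=\fe_{-1}\oplus\fe_0\oplus\fe_1$ be the Lie algebra of type $E_7$, graded by its minuscule coweight. For a suitable $y\in\fe_{-1}$, the product
$$a\circ b=\tfrac12\bigl[[a,y],b\bigr]$$
makes $\fe_1$ the exceptional Jordan algebra of dimension $27$ (\cite{Ko}). Glennie~\cite{Gl} found a homogeneous Jordan polynomial $P$ of degree $8$ in three variables that vanishes on all special Jordan algebras but not on this one. Choose $a_1,a_2,a_3\in\fe_1$ with $P(a_1,a_2,a_3)\neq0$.

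Let $\fu$ be the subalgebra of $\fe\otimes\Qpa[t]/(t^{16})$ generated by $\fn=t\fe_1\oplus t\fe_{-1}$, and let $U$ be the corresponding unipotent group. Let $\Gm$ act on $U$ through the grading of $\fe$. Put $G=U\rtimes\Gm$, and write $\lambda:\Gm\to G$ for the inclusion, which is minuscule. Split $\Sigma$ into halves $\Sigma_+$ and $\Sigma_-$. Since $\dim\fn=54$, we can choose elements $x_\sigma\in\fn$ such that, on each half, they include $0$ and a basis of $\fn$. Consider the datum
$$\Phi=1,\qquad N=0,\qquad \mu_\sigma=\exp(x_\sigma)\lambda^{\pm1}\exp(-x_\sigma)\quad\text{for }\sigma\in\Sigma_\pm.$$
The irreducible representations of $G$ are characters, on which $t_H=t_N=0$. So the datum is admissible and defines a crystalline homomorphism $G_K\to G$. Let $V$ be a faithful representation of $G$. Its composition factors have abelian type by lemma~\ref{charlem} and theorem~\ref{smallthm}.

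We check that the monodromy group $H$ of $V$ is $G$. It maps onto $\Gm$, because the jumps of the corresponding character are nonzero. If $H\neq G$, then the image of $H\cap U$ in $\fn$ is a proper subspace stable under $\Gm$. It is killed by a nonzero linear form $\ell$ that is an eigenvector of $\Gm$. This form defines a two-dimensional representation of $G$ with a basis $e_0,e_1$, in which $\lambda$ has weights $0$ and $\pm1$, and $\exp(x)$ fixes $e_1$ and sends $e_0$ to $e_0+\ell(x)e_1$. The image of $H$ is a torus, so the representation splits under $G_K$. Hence the spaces $\Fil^0_\sigma$ have a common vector outside $\Qpa e_1$. But on one of the two halves $\Fil^0_\sigma$ is the line through $e_0+\ell(x_\sigma)e_1$, and these lines do not all coincide. This contradiction shows that $H=G$.

Finally, compute $P(ta_1,ta_2,ta_3)$ in $L(\fn)$, using the product $\frac12\bigl[[a,ty],b\bigr]$. We obtain an element $z$ with
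$$\pi(z)=t^{15}P(a_1,a_2,a_3)\neq0.$$
If $W$ is narrow, then $\lambda$ has weights $-1,0,1$ at most on $\Endom(W)$. So the product of two endomorphisms $a,b$ of weight one is zero, and $\bigl[[a,y'],b\bigr]=ay'b+by'a$ for $y'$ of weight $-1$. Thus the part of weight one is a Jordan subalgebra of the associative algebra $\Endom(W)$ with product $(a,b)\mapsto ay'b$. It is special, so every equivariant homomorphism $L(\fn)\to\Endom(W)$ kills $z$. Therefore $z\in J$ and $(4)$ fails.
\end{proof}

\end{document}
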